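\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Prob}[Th]{Problem}

\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\nn}{\mathsf{n}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\zs}{z_{\mathrm{site}}}
\newcommand{\ze}{z_{\mathrm{edge}}}
\newcommand{\yy}{\mathbf{y}}

\begin{document}

\title{Bosons on regular graphs: the cavity formula and the infinite tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Z(G)$ be the partition function of the Bose--Hubbard model on a graph $G$ with $v(G)$ vertices. We determine the limit of
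$$\frac{1}{v(G)}\ln Z(G)$$
on large random $d$--regular graphs. In 2009 Semerjian, Tarzia and Zamponi predicted its value by the quantum cavity method. We prove their prediction for all positive values of the temperature, the hopping and the repulsion, and for every chemical potential: the limit is the largest Bethe value of a solution of their self-consistent equation.

We also show that the same number is a lower bound for every finite $d$--regular graph, so the infinite $d$--regular tree is extremal. For this we prove that a $2$-lift never increases the normalized partition function. As a consequence we get two-sided bounds for the model on $\mathbb{Z}^D$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite simple graph with $v(G)$ vertices. To each vertex we attach a Hilbert space with orthonormal basis $|0\rangle,|1\rangle,\dots$ and operators $a|k\rangle=\sqrt{k}\,|k-1\rangle$ and $\nn=a^\dagger a$. The \emph{Bose--Hubbard Hamiltonian} is
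\begin{equation}\label{ham}
H_G=-J\sum_{uv\in E(G)}(a_u^\dagger a_v+a_v^\dagger a_u)+\sum_{v\in V(G)}h_v,\qquad
h=\frac U2\nn(\nn-1)-\mu\nn-\varepsilon(a+a^\dagger).
\end{equation}
Throughout, the hopping $J$, the repulsion $U$ and the inverse temperature $\beta$ are positive, $\mu$ is real, and $\varepsilon\geq0$. The usual model has $\varepsilon=0$; the source $\varepsilon$ is used to define the superfluid order parameter. Put
\begin{equation}
Z(G)=\Tr e^{-\beta H_G},\qquad p(G)=\frac{\ln Z(G)}{v(G)}.
\end{equation}
The free energy per site is $-p(G)/\beta$.

Since the work of Fisher, Weichman, Grinstein and Fisher \cite{FWGF} this has been the standard model for the transition between a Mott insulator and a superfluid. Exact answers are known when the degree tends to infinity. Bru and Dorlas \cite{BD} solved the model on the complete graph. Farhat, P\'erice and Petrat \cite{FPP} recently proved that the ground state energy tends to the mean-field value as the coordination number grows.

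For a fixed degree $d$, Semerjian, Tarzia and Zamponi \cite{STZ} proposed a solution on the random $d$--regular graph. They used the quantum cavity method of \cite{LSS,KRSZ}, which assumes that the long cycles of the graph only provide a self-consistent boundary condition. They arrived at a functional equation, and computed the phase diagram by solving it numerically. For the classical ferromagnetic Ising model the corresponding assumption was justified by Dembo and Montanari \cite{DM}. To our knowledge it has not been justified for the Bose--Hubbard model, and this is the goal of the present paper.
\bigskip

First we describe the equation. A \emph{trajectory} is a finite subset $y$ of $[0,\beta)\times\{+,-\}$. It lists the times when a particle enters or leaves a vertex. Let $\bar y$ be the trajectory with all signs reversed. Let $m$ be the measure on the set $Y$ of trajectories which, on $k$-point sets, is $J^k/k!$ times the image of the product of Lebesgue and counting measures. Thus $m(\{\emptyset\})=1$ and $m(Y)=e^{2\beta J}$. Write $a^+=a^\dagger$ and $a^-=a$. If $y$ consists of the points $(t_j,\sigma_j)$ with $t_1<\dots<t_k$, let
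\begin{equation}\label{W}
W(y)=\Tr\left(e^{-(\beta-t_k)h}a^{\sigma_k}\cdots a^{\sigma_2}e^{-(t_2-t_1)h}a^{\sigma_1}e^{-t_1h}\right).
\end{equation}
All these matrices have non-negative entries. We write $W(y_1,\dots,y_j)$ for the value at the union of $y_1,\dots,y_j$, and we set it to $0$ if two times coincide. We will see that $W(y_1,\dots,y_d)$ is square integrable, so the integrals below are finite.

\begin{Def}
A \emph{cavity solution} is a non-negative $\eta\in L^2(m)$ with $\eta(\emptyset)=1$ such that, for some $z>0$,
\begin{equation}\label{cav}
z\,\eta(y)=\int W(y,\bar y_1,\dots,\bar y_{d-1})\prod_{i=1}^{d-1}\eta(y_i)\,dm(y_i).
\end{equation}
Its \emph{Bethe value} is $B(\eta)=\ln\zs-\frac d2\ln\ze$, where
\begin{equation}
\zs=\int W(\bar y_1,\dots,\bar y_d)\prod_{i=1}^{d}\eta(y_i)\,dm(y_i),\qquad
\ze=\int\eta(y)\eta(\bar y)\,dm(y).
\end{equation}
\end{Def}

Up to normalization, \eqref{cav} is the occupation number form of the equation in \cite{STZ}.

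Let $\TT_d$ be the infinite $d$--regular tree. A vertex is \emph{$r$-good} if its ball of radius $r$ induces a copy of the ball of radius $r$ in $\TT_d$, with the vertex as center. We write $G_i\to\TT_d$ if all degrees are at most $d$ and, for every $r$, the proportion of $r$-good vertices tends to $1$. Our main result is the following.

\begin{Th}\label{main}
Let $d\geq3$. Cavity solutions exist, and $B$ attains a maximum $\Phi_d$ among them. If $G_i\to\TT_d$, then
\begin{equation}
\lim_{i\to\infty}p(G_i)=\Phi_d.
\end{equation}
In particular, $p$ tends to $\Phi_d$ in probability on uniformly random $d$--regular graphs.
\end{Th}

The cavity value also solves an extremal problem.

\begin{Th}\label{extremal}
Every $d$--regular graph $G$ with $d\geq3$ satisfies $p(G)\geq\Phi_d$.
\end{Th}

The limit exists even if the graphs have many short cycles. A graph sequence is \emph{Benjamini--Schramm convergent} if, for every $r$, the distribution of the ball of radius $r$ around a uniformly chosen vertex converges.

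\begin{Th}\label{BS}
If $(G_i)$ is a Benjamini--Schramm convergent sequence with bounded degrees, then $p(G_i)$ converges.
\end{Th}

Note that $\partial_\mu p/\beta$ is the density of particles, and $\partial_\varepsilon p/(2\beta)$ is the average of the order parameter $\langle a_v\rangle$. Let $e_0(G)$ be the smallest eigenvalue of $H_G$ divided by $v(G)$.

\begin{Cor}\label{obs}
Let $G_i\to\TT_d$, where $d\geq 3$.

\noindent (a) Let $\lambda$ be one of the parameters $\mu$ and $\varepsilon$, with $\varepsilon>0$ in the second case. For all but countably many values of $\lambda$, every cavity solution $\eta$ with $B(\eta)=\Phi_d$ satisfies
\begin{equation}\label{obs-eq}
\lim_{i\to\infty}\partial_\lambda p(G_i)=\frac1{\zs}\int\partial_\lambda W(\bar y_1,\dots,\bar y_d)\prod_{j=1}^d\eta(y_j)\,dm(y_j).
\end{equation}

\noindent (b) The limit $e_d=-\lim_{\beta\to\infty}\Phi_d/\beta$ exists and $e_0(G_i)\to e_d$. Moreover, $e_0(G)\leq e_d$ for every $d$--regular graph $G$.
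\end{Cor}

\subsection{Methods}
Given signs $s_{uv}=\pm1$ on the edges of $G$, the corresponding \emph{$2$-lift} has vertex set $V(G)\times\{0,1\}$. For $uv\in E(G)$, it joins $(u,j)$ to $(v,j)$ if $s_{uv}=1$, and to $(v,1-j)$ if $s_{uv}=-1$.

\begin{Th}\label{lift}
If $G'$ is a $2$-lift of $G$, then $Z(G')\leq Z(G)^2$.
\end{Th}

Csikv\'ari \cite{Cs1,Cs2} proved inequalities of this form for matchings and for classical spin systems, and used them to show that the tree is extremal. The proof in \cite{Cs2} splits the doubled interaction into a symmetric and an antisymmetric part, and makes the latter non-negative by a diagonal conjugation. We do the same with the boson operators. This is also close to the duplicated variables of Ginibre \cite{Gin}.

For Theorem~\ref{main} we truncate the model and show that, when $\varepsilon>0$, its partition function has no zeros in a strip around the real $\mu$-axis. This is a theorem of Lee--Yang type. The proof uses the contraction method of Asano \cite{As} and arguments on stable polynomials as in \cite{HL,BB}. For related results on quantum systems see Suzuki and Fisher \cite{SF} and the recent papers \cite{WBGL,RT,Wei}. Analytic continuation then carries locality from low density to every density; for classical graph polynomials compare \cite{CF}. We compute the limit by the rewiring of Bandyopadhyay and Gamarnik \cite{BG}. Finally, a first moment count shows that no cavity solution has a larger value. For finitely many spin values such a count appears in \cite{DMSS}.

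\subsection{Consequences for the cubic lattice}
In \cite{STZ} the solution with $d=2D$ serves as an approximation to the model on $\mathbb{Z}^D$. We can determine the sign of the error in the free energy. Let $\mathbb{Z}_L^D$ be the discrete torus, and let $p(\mathbb{Z}^D)=\lim_{L}p(\mathbb{Z}_L^D)$.

\begin{Cor}\label{torus}
For $D\geq2$ and $L\geq3$ we have
\begin{equation}
\Phi_{2D}\leq p(\mathbb{Z}^D)\leq p(\mathbb{Z}_{2L}^D)\leq p(\mathbb{Z}_L^D).
\end{equation}
\end{Cor}

Indeed, doubling one side of a torus is a $2$-lift, and the first inequality follows from Theorem~\ref{extremal}.
\bigskip

Section~\ref{warm} contains the proof of Theorem~\ref{lift}. Section~\ref{prep} collects the estimates that deal with the unbounded operators. In Section~\ref{zeros} we prove that the correlations of the truncated model are local. In Section~\ref{limit} we prove Theorem~\ref{BS} and construct a cavity solution that gives the limit. The remaining proofs are completed in Section~\ref{max}, and Section~\ref{end} lists some open problems.

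\section{Warm-up: $2$-lifts}\label{warm}

In every Hamiltonian of this paper, the off-diagonal terms are infinitesimally bounded with respect to $\sum_v\nn_v^2$, and the vectors with finitely many particles form a core. Hence partition functions are finite, and they are limits of the partition functions of the compressions to bounded particle numbers.

\begin{proof}[Proof of Theorem~\ref{lift}]
Define operators $b_v$ and $c_v$ by
\begin{equation}
a_{(v,0)}=\frac{b_v+ic_v}{\sqrt2},\qquad a_{(v,1)}=\frac{b_v-ic_v}{\sqrt2}.
\end{equation}
This is a unitary change of modes, so the occupation numbers of the $b_v$ and $c_v$ label an orthonormal basis in which $b_v$ and $c_v$ have non-negative entries. Dropping the index $v$, we have $\nn_0+\nn_1=b^\dagger b+c^\dagger c$ and $\nn_0-\nn_1=i(b^\dagger c-c^\dagger b)$. Hence
\begin{equation}
(\nn_0-\nn_1)^2=b^\dagger b\,cc^\dagger+c^\dagger c\,bb^\dagger-(b^\dagger)^2c^2-(c^\dagger)^2b^2.
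\end{equation}
Since $2(\nn_0^2+\nn_1^2)=(\nn_0+\nn_1)^2+(\nn_0-\nn_1)^2$, we obtain
\begin{align}
-H_{G'}=\Delta&+\frac U4\sum_v\left((b_v^\dagger)^2c_v^2+(c_v^\dagger)^2b_v^2\right)+\sqrt2\,\varepsilon\sum_v(b_v+b_v^\dagger)\\
&+J\sum_{uv\in E(G)}\left(b_u^\dagger b_v+b_v^\dagger b_u+s_{uv}(c_u^\dagger c_v+c_v^\dagger c_u)\right),\notag
\end{align}
where $\Delta$ is diagonal and does not depend on the signs.

Compress this matrix to the states with at most $M$ particles in total, and add a multiple of the identity that makes the diagonal non-negative. The trace of any power of the result is a polynomial in the $s_{uv}$ with non-negative coefficients. It is therefore largest when all signs are $1$, that is, for two disjoint copies of $G$. Sum the exponential series and let $M\to\infty$.
\end{proof}

\section{Trajectories, densities and truncation}\label{prep}

From now on all graphs have maximum degree at most $d$. The letter $C$ denotes constants that do not depend on the graph.

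For an integer $N\geq1$, the \emph{truncated model} has the states $|0\rangle,\dots,|N\rangle$ at each vertex. We keep $\nn|k\rangle=k|k\rangle$, and in \eqref{ham} and \eqref{W} we replace $a$ by
\begin{equation}
a_N|k\rangle=\sqrt{k\left(1-\frac{k-1}N\right)}\,|k-1\rangle .
\end{equation}
We denote the resulting quantities by $Z_N$, $p_N$, $W_N$ and $B_N$. The value $N=\infty$ stands for the original model.

Orient the edges of $G$, and expand $e^{-\beta H_G}$ in powers of $J$. Each hop creates a particle at one end of an edge and annihilates one at the other end. The trace factorizes over the vertices, so for $1\leq N\leq\infty$ we get
\begin{equation}\label{dyson}
Z_N(G)=\int\prod_{v\in V(G)}W_N\big((y_{v,e})_{e\ni v}\big)\prod_{e\in E(G)}dm(y_e).
\end{equation}
Here $y_{v,e}=y_e$ if $e$ points to $v$, and $y_{v,e}=\bar y_e$ otherwise. For $N=\infty$ one first bounds the occupation numbers and then uses monotone convergence.

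We can expand in $\varepsilon$ too. This writes $W_N(y)$ as an integral of non-negative weights over the paths of the occupation number. It shows that $W_N(y)$ is increasing in $N$, $\mu$ and $\varepsilon$, that it tends to $W(y)$ as $N\to\infty$, and that it is log-convex in $\mu$ and in $\ln\varepsilon$. The constant path $0$ gives $W_N(\emptyset)\geq1$. By \eqref{dyson}, it follows that $1\leq Z_N(G-S)\leq Z_N(G)$ for $S\subseteq V(G)$.

The same expansion for three sites gives
\begin{equation}\label{L3}
\int W(y_1,\dots,y_d)^3\,dm^d=\Tr e^{-\beta\left(h_1+h_2+h_3-dJ(a_1a_2a_3+a_1^\dagger a_2^\dagger a_3^\dagger)\right)}<\infty,
\end{equation}
since the cubic term is of order $\nn^{3/2}$. As $m$ is finite, we also have $W\in L^2(m^d)$.

\begin{Lemma}\label{density}
Let $1\leq N\leq\infty$. Allow parallel edges, hoppings $J_e\in[0,J]$ and sources $\varepsilon_v\in[0,\varepsilon+1+dJ]$. On any edge, allow $a_ua_v+a_u^\dagger a_v^\dagger$ in place of $a_u^\dagger a_v+a_v^\dagger a_u$. Then the Gibbs state satisfies $\langle\nn_v^2\rangle\leq C$ for all $v$. The constant is independent of $N$, and it can be chosen uniformly for $\beta\geq1$.

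Consequently, for fixed $\beta$, the derivatives of $\ln Z_N$ with respect to each $J_e$ and each $\varepsilon_v$ are bounded by a constant independent of $N$.
\end{Lemma}

\begin{proof}
The Gibbs state $\rho$ minimizes $\Tr(H\rho)-S(\rho)/\beta$, where $S$ is the von Neumann entropy. Compare it with the state obtained by tracing out $v$ and putting $v$ into the state $|0\rangle$. In the new state, every term of $H$ that involves $v$ has expectation $0$, and the other terms keep their expectations. By subadditivity, the entropy drops by at most $S(\rho_v)$, where $\rho_v$ is the marginal at $v$. Furthermore,
\begin{equation}\label{ent}
S(\rho_v)\leq\langle\nn_v\rangle+\ln\sum_{k\geq0}e^{-k}\leq\langle\nn_v\rangle+1.
\end{equation}
So the terms involving $v$ have total expectation at most $(\langle\nn_v\rangle+1)/\beta$ in $\rho$.

By the Cauchy--Schwarz inequality, $|\langle a_v+a_v^\dagger\rangle|\leq\langle\nn_v\rangle+1$, and both kinds of edge operators have expectation at most $\langle\nn_u+\nn_v\rangle+1$ in absolute value. Hence
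$$\langle\nn_v^2\rangle\leq C\left(1+\max_u\langle\nn_u\rangle\right)\leq C\left(1+\max_u\langle\nn_u^2\rangle^{1/2}\right).$$
Choosing $v$ to maximize the left side gives the bound. The derivatives in the last statement are $\beta$ times the expectations that we have just estimated.
\end{proof}

\begin{Lemma}\label{trunc}
Let $p_N^*(G)$ be the value of $p_N(G)$ with source $\varepsilon+1/N$. Then
$$\lim_{N\to\infty}\sup_G|p_N^*(G)-p(G)|=0.$$
\end{Lemma}

\begin{proof}
Lemma~\ref{density} gives $|p_N^*-p_N|\leq C/N$, and \eqref{dyson} gives $p_N\leq p$. It remains to bound $p_N$ from below.

Extend $a_N$ to all occupation numbers by setting $a_N|k\rangle=0$ for $k>N$. Let $H'$ be the operator \eqref{ham} on the original space with $a_N$ in place of $a$. Since $1-\sqrt{1-x}\leq x$ on $[0,1]$, we have $(a-a_N)^\dagger(a-a_N)\leq\nn^2/N$. By Lemma~\ref{density} and the Cauchy--Schwarz inequality, $\langle H'-H_G\rangle\leq Cv(G)/\sqrt N$ in the Gibbs state of $H_G$. Using this state in the variational principle for $H'$, we get
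$$\ln\Tr e^{-\beta H'}\geq\ln Z(G)-Cv(G)/\sqrt N.$$
Under $H'$ a vertex with more than $N$ particles is frozen and does not interact. With $\tau_N=\sum_{k>N}e^{-\beta(Uk(k-1)/2-\mu k)}$, this gives
$$\Tr e^{-\beta H'}=\sum_{S\subseteq V(G)}\tau_N^{|S|}Z_N(G-S)\leq(1+\tau_N)^{v(G)}Z_N(G).$$
As $\tau_N\to0$, the lemma follows.
\end{proof}

\section{Zeros and locality}\label{zeros}

In this section $N$ is finite and $\varepsilon>0$, and we drop the index $N$. Let
$$\Sigma=\left\{\mu\in\mathbb{C}:|\im\mu|<2\varepsilon/\sqrt N\right\}.$$

\subsection{A zero-free strip}

\begin{Lemma}\label{LY}
Let $k\geq0$ and $0\leq t_1\leq\dots\leq t_k<\beta$, and let each $A_j$ be one of the operators $a_v^\pm$. If $\mu\in\Sigma$ and $\re z_j>0$ for all $j$, then
\begin{equation}\label{LY-eq}
\Tr\left(e^{-(\beta-t_k)H_G}(1+z_kA_k)\cdots e^{-(t_2-t_1)H_G}(1+z_1A_1)e^{-t_1H_G}\right)\neq0.
\end{equation}
For $k=0$ this means that $Z(G)\neq0$.
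\end{Lemma}

\begin{proof}
After a diagonal similarity, the states are the polynomials $f$ that are homogeneous of degree $N$ in each pair of variables $(x_v,w_v)$, and
$$a=w\partial_x,\qquad a^\dagger=\frac1Nx\partial_w,\qquad\nn=x\partial_x.$$
Let $\Omega=\{(x,w):\re(x\bar w)>0\}$ and $\Omega^*=\{(x,w)\neq(0,0):\re(x\bar w)\geq0\}$. Call $f$ \emph{stable} if it has no zero in $\Omega^{V(G)}$. We will use repeatedly that the product of two numbers in the open right half-plane, or of two numbers in the open left half-plane, does not lie in $(-\infty,0]$. The following operators preserve stability.
\medskip

(i) \emph{The operators $1+za_v^\pm$ with $\re z\geq0$.} Fix the other variables in $\Omega$. Then $f$ is a product of $N$ linear forms $\alpha x+\gamma w$ with $\re(\alpha\bar\gamma)\geq0$. So $af/f$ is a sum of terms $\alpha w/(\alpha x+\gamma w)$, each of which is zero or has positive real part on $\Omega$. Hence $1+z\,af/f\neq0$. For $a^\dagger$, exchange $x$ and $w$.

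(ii) \emph{The operators $1+ta_u^\dagger a_v$ with $t\geq0$.} Fix a point of $\Omega^{V(G)}$. By (i), the roots of the polynomial $z\mapsto(1+za_u^\dagger)(1+za_v)f$ have negative real part. If $a_u^\dagger a_vf\neq0$, then there are two roots, and their product is $f/(a_u^\dagger a_vf)$. This cannot be $-t$.

(iii) \emph{The operators $e^{-t\nn_v^2}$ with $t\geq0$.} For $\kappa>0$ the ratio $(\kappa+\nn)f/f=\kappa+(x/w)(af/f)$ does not vanish, by the proof of (i). The operator $e^{-\nn/\kappa}$ only rescales $x$. Now
$$e^{-t\nn^2}=\lim_{\kappa\to\infty}\left((1+\nn/\kappa)e^{-\nn/\kappa}\right)^{\lfloor2t\kappa^2\rfloor}.$$
The limit is invertible, so Hurwitz's theorem applies.

(iv) \emph{The operators $e^{tL_v}$ with $t>0$, where $L=(\mu+U/2)\nn+\varepsilon(a+a^\dagger)$.} This operator is composition with the linear flow
$$\dot x=(\mu+U/2)x+\varepsilon w,\qquad\dot w=\varepsilon x/N.$$
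For $(x,w)\neq(0,0)$ and $\mu\in\Sigma$, the function $q=\re(x\bar w)$ satisfies
$$\dot q-(\re\mu+U/2)q=\varepsilon|w|^2+\frac\varepsilon N|x|^2-\im\mu\cdot\im(x\bar w)>0.$$
So the flow maps $\Omega^*$ into $\Omega$. In particular, if $f$ is stable, then $\prod_ve^{tL_v}f$ has no zero even in $(\Omega^*)^{V(G)}$.
\medskip

Let $T$ be a product of operators of these four types whose leftmost factor is $\prod_ve^{tL_v}$. We claim that $\Tr T\neq0$. For fixed $(x_v',w_v')\in\Omega^*$, the polynomial $K=\prod_v(x_vx_v'+w_vw_v')^N$ is stable. Hence $TK$ does not vanish when all pairs, primed and unprimed, lie in $\Omega^*$.

Polarize each pair. That is, introduce $N$ new pairs $(x_l,w_l)$ and replace $x^jw^{N-j}$ by
$$\binom Nj^{-1}\sum_{|S|=j}\ \prod_{l\in S}x_l\prod_{l\notin S}w_l.$$
The Grace--Walsh--Szeg\H{o} theorem (see \cite{BB}) says that a symmetric multi-affine polynomial takes the same values on a power of a closed disc as on its diagonal. A linear change of $(x,w)$ turns the projectivization of $\Omega^*$ into a closed disc. So the polarization of $TK$ does not vanish when all pairs lie in $\Omega^*$.

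Next we contract each new pair with its primed partner, by the rule
$$P\,ww'+Q\,xw'+Q'wx'+R\,xx'\ \longmapsto\ P+R.$$
This preserves non-vanishing in the remaining variables. Indeed, $R\neq0$, and both roots of $P+(Q+Q')\zeta+R\zeta^2$ have negative real part, so $P/R\neq-1$. After all contractions we are left with a non-zero number, and this number is $\Tr T$. For a single vertex, the off-diagonal entries of $T$ do not contribute, and $T_{jj}$ gets the coefficient $\binom Nj\cdot\binom Nj^{-2}\cdot\binom Nj=1$. For several vertices these coefficients multiply. This proves the claim.

By the Lie--Trotter formula, the trace in \eqref{LY-eq} is a locally uniform limit of traces of such products $T$, as a function of $(\mu,z_1,\dots,z_k)$. It is positive when all these variables are real. Hurwitz's theorem completes the proof.
\end{proof}

\subsection{Correlations are local}
Let $R\subseteq V(G)$, and let $\yy=(y_v)_{v\in R}$ be a family of trajectories, each with distinct times, with $k$ points in total. Order the points by time, and let $A_j=a_v^\sigma$ if the $j$-th point is $(t_j,\sigma)\in y_v$. We denote by $\langle\yy\rangle_G$ the coefficient of $z_1\cdots z_k$ in the trace \eqref{LY-eq}, divided by $Z(G)$. Equivalently, $Z(G)\langle\yy\rangle_G$ is the integral \eqref{dyson} with $y_v$ added to the arguments of $W$ at each $v\in R$. For real $\mu$, H\"older's inequality for Schatten norms and $\|a\|\leq\sqrt N$ give
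\begin{equation}\label{holder}
0\leq\langle\yy\rangle_G\leq N^{k/2}.
\end{equation}
Note that the function $y\mapsto N^{|y|}$ is $m$-integrable.

\begin{Prop}\label{local}
Fix $\yy$ and a real $\mu$. Let $G_r$ and $G_r'$ be graphs containing $R$ in which the vertices within distance $r$ of $R$ induce the same graph. Then
$$\lim_{r\to\infty}\left(\langle\yy\rangle_{G_r}-\langle\yy\rangle_{G_r'}\right)=0.$$
\end{Prop}

\begin{proof}
\emph{Step 1: very negative $\mu$.} As $\mu\to-\infty$, the operator $e^{-th}$ tends to the projection onto $|0\rangle$ for every $t>0$. So $W(y)$ decreases to $0$ for $y\neq\emptyset$. Let $\delta$ be the $L^2(m^d)$ norm of $W$ on the complement of $(\emptyset,\dots,\emptyset)$. Then $\delta\to0$, and we assume that $8ed\,4^d\delta<1$.

Divide each vertex factor in \eqref{dyson} by $W(\emptyset)\geq1$, and split the integral according to the set $F$ of edges with $y_e\neq\emptyset$. This gives
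$$\langle\yy\rangle_G=\frac1{\Xi(G)}\sum_{F\subseteq E(G)}\omega^{\yy}(F),\qquad\Xi(G)=\sum_{F\subseteq E(G)}\omega(F).$$
Both weights are non-negative and multiplicative over the components of $(V(G),F)$. Every variable occurs in exactly two vertex factors. By the generalized Cauchy--Schwarz inequality \cite{Fin}, such an integral is at most the product of the $L^2$ norms of its factors. A vertex without inserted points thus contributes at most $\delta$ if it is covered by $F$, and $1$ otherwise. A vertex of $R$ contributes at most a constant depending on $\yy$.

Glue $G_r$ and $G_r'$ along their common part to get a graph of maximum degree at most $2d$. We have
\begin{equation}\label{swap}
\langle\yy\rangle_{G_r}-\langle\yy\rangle_{G_r'}=\frac1{\Xi(G_r)\Xi(G_r')}\sum_{F,F'}\left(\omega^{\yy}(F)\omega(F')-\omega(F)\omega^{\yy}(F')\right).
\end{equation}
Let $S$ be the set of vertices connected to $R$ by $F\cup F'$. If $|S|<r$, then $S$ lies in the common part, and we may exchange $F$ and $F'$ inside $S$. This involution preserves $S$ and changes the sign of the summand, so these terms cancel.

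A graph of maximum degree $2d$ has at most $(2ed)^j$ connected $j$-sets containing a given vertex. Hence there are at most $(8ed)^s$ possible sets $S$ of size $s$. There are at most $4^{ds}$ choices for the parts of $F$ and $F'$ inside $S$, and each has weight at most $C\delta^{s-|R|}$. The parts outside $S$ have total weight at most $\Xi(G_r)\Xi(G_r')$. So \eqref{swap} is at most
$$C\delta^{-|R|}\sum_{s\geq r}(8ed\,4^d\delta)^s$$
in absolute value, and this tends to $0$.
\medskip

\emph{Step 2: analytic continuation.} For $I\subseteq\{1,\dots,k\}$, let $Z_I$ be the trace in \eqref{LY-eq} with $z_j=1$ for $j\in I$ and $z_j=0$ otherwise. By Lemma~\ref{LY}, $Z_I$ has no zero in $\Sigma$. For $j\notin I$, write $Z_{I\cup\{j\}}/Z_I=1+g(\mu)$. The same lemma shows that $1+zg(\mu)\neq0$ whenever $\re z>0$. Hence $\re g\geq0$ on $\Sigma$. For real $\mu$, \eqref{holder} gives $0\leq g\leq(1+\sqrt N)^k$.

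Holomorphic functions with non-negative real part that are uniformly bounded at one point are uniformly bounded on compact sets. So on compact subsets of $\Sigma$ the functions $g$ are bounded independently of $G$. The same is then true of the products $Z_I/Z_\emptyset$, and of
$$\langle\yy\rangle_G=\sum_I(-1)^{k-|I|}Z_I/Z_\emptyset.$$
Thus the differences in the statement are locally uniformly bounded holomorphic functions on $\Sigma$. By Step 1 they tend to $0$ on a real half-line. By Vitali's theorem they tend to $0$ on all of $\Sigma$.
\end{proof}

Since the two sequences are arbitrary, the convergence in Proposition~\ref{local} is uniform over the choice of the graphs.

\section{The limit value}\label{limit}

\begin{proof}[Proof of Theorem~\ref{BS}]
By Lemma~\ref{trunc}, it is enough to consider a truncated model with a positive source. At $J=0$ the value $p_N(G)$ does not depend on $G$, and
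$$\partial_Jp_N(G)=\frac\beta{v(G)}\sum_v\sum_{u:\,uv\in E(G)}\langle a_u^\dagger a_v\rangle.$$
By Proposition~\ref{local}, the inner sum is determined by the ball of radius $r$ around $v$, up to an error that tends to $0$ uniformly as $r\to\infty$. So $\partial_Jp_N(G_i)$ converges for each $J>0$. It is bounded by \eqref{holder}, and we may integrate in $J$.
\end{proof}

\subsection{The truncated model}

\begin{Prop}\label{finiteN}
Let $N$ be finite, and take the source $\varepsilon+1/N$. This model has a cavity solution $\eta^N$ such that $p_N^*(G_i)\to B_N(\eta^N)$ whenever $G_i\to\TT_d$. Moreover, $\|\eta^N\|_2\leq C$ with $C$ independent of $N$.
\end{Prop}

\begin{proof}
Let $T_r$ be the rooted tree of depth $r$ in which every vertex of depth less than $r$ has $d-1$ children. Let $\eta_r(y)=\langle y\rangle_{T_r}$, where $y$ is placed at the root. Then $\eta_r(\emptyset)=1$. By \eqref{dyson}, the function $\eta_{r+1}$ is proportional to the right side of \eqref{cav} evaluated with $W_N$ and $\eta_r$. By Proposition~\ref{local} the functions $\eta_r$ converge pointwise, and by \eqref{holder} they converge in $L^2(m)$. Their limit $\eta^N$ is therefore a cavity solution.

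Join the roots $u,v$ of two copies of $T_r$ by the term $-J(a_ua_v+a_u^\dagger a_v^\dagger)$. Expanding in this term shows that it multiplies the partition function by $\int\eta_r^2\,dm$. So $\|\eta_r\|_2\leq C$ by Lemma~\ref{density}, uniformly in $r$ and $N$.

It remains to find the limit, and here we use the rewiring of \cite{BG}. Let $r\geq2$, and let $u$ and $v$ be $r$-good vertices of a graph $G$ at distance more than $4r$. Denote their neighbours by $u_1,\dots,u_d$ and $v_1,\dots,v_d$. Let $G^-=G-u-v$, and let $G'$ be obtained from $G^-$ by adding the edges $u_jv_j$. In the following formulas, the trajectories inside the brackets are placed at $u_1,\dots,u_d,v_1,\dots,v_d$. By \eqref{dyson},
\begin{align*}
\frac{Z_N(G)}{Z_N(G^-)}&=\int W_N(\bar y_1,\dots,\bar y_d)W_N(\bar y_1',\dots,\bar y_d')\,\langle y_1,\dots,y_d,y_1',\dots,y_d'\rangle_{G^-}\,dm^{2d},\\
\frac{Z_N(G')}{Z_N(G^-)}&=\int\langle y_1,\dots,y_d,\bar y_1,\dots,\bar y_d\rangle_{G^-}\,dm^d.
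\end{align*}
In $G^-$, the neighbourhood of radius $r-1$ of these $2d$ vertices consists of $2d$ disjoint copies of $T_{r-1}$. Correlations in a disjoint union factorize. So by Proposition~\ref{local} and dominated convergence, the two ratios tend to $\zs^2$ and $\ze^d$ as $r\to\infty$, where $\zs$ and $\ze$ belong to $\eta^N$. Thus
\begin{equation}\label{step}
\left|\ln Z_N(G)-\ln Z_N(G')-2B_N(\eta^N)\right|\leq\gamma_r,
\end{equation}
where $\gamma_r\to0$ and $\gamma_r$ does not depend on $G$.

Every $r$-good vertex $x\notin\{u,v\}$ of $G$ is still $r$-good in $G'$. Its ball is unchanged if it contains neither $u$ nor $v$. Suppose that it contains $u$, and that the path from $x$ to $u$ ends with the edge $u_ju$. Then the branch of the ball starting at $u$ is replaced by the branch of the same depth that starts at $v_j$ and leads away from $v$. The new branch is a full tree because $v$ is $r$-good. Since $u$ and $v$ are far apart, it is disjoint from the rest of the ball and is joined to it only by the edge $u_jv_j$.

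Start from $G_i$ and repeat the operation as long as possible. The final graph has at most $d^{4r+1}$ vertices that are $r$-good, and $o(v(G_i))$ others. By Lemma~\ref{density}, the logarithm of its partition function is $o(v(G_i))$. Summing \eqref{step}, we get
$$\limsup_{i\to\infty}|p_N^*(G_i)-B_N(\eta^N)|\leq\gamma_r.$$
Now let $r\to\infty$.
\end{proof}

\subsection{Removing the truncation}

\begin{Prop}\label{exist}
The Bose--Hubbard model has a cavity solution $\eta^*$ such that $p(G_i)\to B(\eta^*)$ whenever $G_i\to\TT_d$.
\end{Prop}

\begin{proof}
Let $W_N^*$ be the kernel $W_N$ with source $\varepsilon+1/N$. It lies between $W_N$ with source $\varepsilon$ and $W$ with source $\varepsilon+1/N$. Both of these converge monotonically to $W$ almost everywhere. By \eqref{L3} for the source $\varepsilon+1$ and dominated convergence, $W_N^*\to W$ in $L^2(m^d)$.

The functions $\eta^N$ are bounded in $L^2(m)$, so a subsequence converges weakly to some $\eta^*\geq0$. Since $\emptyset$ is an atom of $m$, we have $\eta^*(\emptyset)=1$. Along this subsequence, the tensor powers $(\eta^N)^{\otimes(d-1)}$ converge weakly to $(\eta^*)^{\otimes(d-1)}$, as one sees by testing against product functions.

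The integral operator from $L^2(m^{d-1})$ to $L^2(m)$ with kernel $W(y,\bar y_1,\dots,\bar y_{d-1})$ is Hilbert--Schmidt, hence compact. So the right sides of the cavity equations for $\eta^N$ converge in norm to the right side of \eqref{cav} for $\eta^*$. The constants $z$ are the values of these right sides at $\emptyset$, so they converge too, and they are at least $1$. It follows that $\eta^N\to\eta^*$ in norm and that $\eta^*$ is a cavity solution. Since $\zs,\ze\geq1$, we also get $B_N(\eta^N)\to B(\eta^*)$. Lemma~\ref{trunc} and Proposition~\ref{finiteN} finish the proof.
\end{proof}

\section{Proofs of Theorems~\ref{main} and~\ref{extremal}}\label{max}

We still have to show that no cavity solution has a larger Bethe value than $\eta^*$. We prove a slightly more general statement.

\begin{Prop}\label{var}
Let $\nu$ be a probability measure on $Y^d$ that is invariant under permutations of the coordinates. Suppose that its marginal $\pi$ is invariant under $y\mapsto\bar y$, and that $d\nu=\psi W\,dm^d$ with $\ln\psi\in L^1(\nu)$. Then
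\begin{equation}\label{var-eq}
B(\eta^*)\geq-\int\ln\psi\,d\nu+\frac d2\int\ln\frac{d\pi}{dm}\,d\pi.
\end{equation}
\end{Prop}

\begin{proof}
\emph{Step 1: a finite alphabet.} Cut $[0,\beta)$ into $2^k$ equal intervals. Partition the trajectories with at most $k$ points into \emph{cells}, according to the number of points of each sign in each interval. The other trajectories form one more cell. Sign reversal permutes the cells and preserves $m$.

Let $w_k$ be the function on $Y^d$ that equals the infimum of $W$ on each product of cells. Where the times are distinct, $W$ is locally a sum of non-negative continuous functions, so it is lower semicontinuous. Hence $w_k\to W$ almost everywhere. Fix $\theta>0$, and let $A_k=\{w_k\geq e^{-\theta}W>0\}$. Then $\nu(A_k)\to1$.

Let $q$ be the distribution of the $d$-tuple $\mathbf c$ of cells under $\nu(\cdot\mid A_k)$, and let $q_1$ be its marginal. Put
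$$\hat q(c)=\min(q_1(c),q_1(\bar c)),\qquad\alpha=1-\sum_c\hat q(c),$$
and
\begin{equation}\label{Fk}
F_k=-\sum_{\mathbf c}q(\mathbf c)\ln\frac{q(\mathbf c)}{w_k(\mathbf c)m^d(\mathbf c)}+\frac d2\sum_c\hat q(c)\ln\frac{\hat q(c)}{m(c)}.
\end{equation}
By Jensen's inequality on each product of cells, the first sum is at most
$$\theta-\ln\nu(A_k)+\frac1{\nu(A_k)}\int_{A_k}\ln\psi\,d\nu,$$
which tends to $\theta+\int\ln\psi\,d\nu$. The step functions $q_1(c)/m(c)$ converge to $d\pi/dm$ in $L^1(m)$, by martingale convergence and $\nu(A_k)\to1$. Since $\pi$ is invariant under sign reversal, the same holds for $\hat q(c)/m(c)$. In particular, $\alpha\to0$. Fatou's lemma applies to the second sum, because $x\ln x\geq-1$ and $m$ is finite. Hence $\liminf_kF_k$ is at least the right side of \eqref{var-eq} minus $\theta$.
\medskip

\emph{Step 2: counting graphs.} Fix $k$, and take $n$ vertices with $d$ numbered half-edges each. Fix integers $nq(\mathbf c)+O(1)$ with sum $n$, equal to $0$ when $q(\mathbf c)=0$. A \emph{labelling} assigns a cell to each half-edge so that these integers are the numbers of vertices with the patterns $\mathbf c$. There are $\exp(-n\sum q\ln q+o(n))$ labellings.

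Choose even integers $n_c=n_{\bar c}=dn\hat q(c)-O(1)$, not exceeding the number of half-edges with label $c$, and equal to $0$ when $\hat q(c)=0$. Let $M=\sum_cn_c$. For each labelling select $n_c$ half-edges with label $c$. Consider all matchings of the selected half-edges that pair the label $c$ with the label $\bar c$. By Stirling's formula, their number is $e^{o(n)}\prod_c(n_c/e)^{n_c/2}$.

Each matching gives a multigraph with $dn-M$ unmatched half-edges. Every $n_c$ is zero or of order $n$, so $\ell$ prescribed pairs occur in a random matching with probability $O(n^{-\ell})$. Thus the expected number of cycles of any fixed length is bounded. If $g_n\to\infty$ slowly enough, then at least half of the matchings give at most $\sqrt n$ cycles of length at most $g_n$.

The number of all matchings covering $M$ of the $dn$ half-edges is
$$\binom{dn}M(M-1)!!=e^{dn\mathcal{H}(\alpha)+o(n)}(M/e)^{M/2},$$
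where $\mathcal{H}$ is the binary entropy. By averaging and $M\leq dn$, some multigraph $\Gamma$ with at most $\sqrt n$ short cycles arises from at least
\begin{equation}\label{count}
\exp\left(n\left(-\sum q\ln q+\frac d2\sum\hat q\ln\hat q-d\,\mathcal{H}(\alpha)-o(1)\right)\right)
\end{equation}
labellings. In these labellings a loop can only carry the cell $\{\emptyset\}$, because $w_k$ vanishes on products of cells in which two times can coincide. So we may erase the loops.

Let $Z^*$ be the integral \eqref{dyson} for $\Gamma$, with one more integration variable for each unmatched half-edge. Different labellings give disjoint parts of the domain of integration. Each of the labellings above contributes at least
\begin{equation}\label{weight}
\exp\left(n\left(\sum_{\mathbf c}q(\mathbf c)\ln w_k(\mathbf c)+d\sum_c\left(q_1(c)-\frac{\hat q(c)}2\right)\ln m(c)-o(1)\right)\right).
\end{equation}
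Multiplying \eqref{count} and \eqref{weight}, we get $\ln Z^*\geq n(F_k-d\,\mathcal{H}(\alpha)-o(1))$.
\medskip

\emph{Step 3: comparison with the limit.} The number $Z^*$ is the partition function of the Bose--Hubbard model on $\Gamma$ in which each unmatched half-edge raises the source at its vertex by $J$. Remove these extra sources, and delete an edge from each short cycle. We obtain a simple graph $G$ of girth more than $g_n$, in which all but $(d\alpha+o(1))n$ vertices have degree $d$. By Lemma~\ref{density},
$$p(G)\geq F_k-d\,\mathcal{H}(\alpha)-C\alpha-o(1).$$
Let $\theta=1/i$, choose $k$ large in terms of $i$, and then choose $n$ large. This gives a sequence $G_i\to\TT_d$ for which $\liminf p(G_i)$ is at least the right side of \eqref{var-eq}. By Proposition~\ref{exist}, $p(G_i)\to B(\eta^*)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\eta$ be any cavity solution. Define $\nu$ by $d\nu=\psi W\,dm^d$, where
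$$\psi(y_1,\dots,y_d)=\frac1{\zs}\prod_{j=1}^d\eta(\bar y_j).$$
By \eqref{cav}, its marginal $\pi$ has density $\eta(y)\eta(\bar y)/\ze$, which is invariant under sign reversal. By \eqref{cav}, \eqref{L3} and H\"older's inequality, we have $\eta\in L^3(m)$. Since $\eta|\ln\eta|\leq1+2\eta^{3/2}$, it follows that $\ln\eta\in L^1(\pi)$. Proposition~\ref{var} now gives
$$B(\eta^*)\geq\ln\zs-d\int\ln\eta\,d\pi+\frac d2\left(2\int\ln\eta\,d\pi-\ln\ze\right)=B(\eta).$$
So $\Phi_d=B(\eta^*)$, and the convergence follows from Proposition~\ref{exist}. Finally, for fixed $r$, the proportion of $r$-good vertices in a random $d$--regular graph tends to $1$ in probability.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{extremal}]
We follow the scheme of \cite{Cs1,Cs2}, which rests on an observation of Linial. Suppose that a graph has girth $g$ and has $X$ cycles of length $g$. A uniformly random $2$-lift has no shorter cycles, and on average it has $X$ cycles of length $g$. The trivial lift has $2X$, so some lift has fewer than $X$. Iterating, we get a sequence $G=G_0,G_1,\dots$ of successive $2$-lifts whose girth tends to infinity. By Theorem~\ref{lift} the sequence $p(G_i)$ is non-increasing, and by Theorem~\ref{main} it tends to $\Phi_d$.
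\end{proof}

\begin{proof}[Proof of Corollary~\ref{obs}]
(a) The functions $p(G_i)$ are convex in $\lambda$. So their limit $\Phi_d$ is differentiable outside a countable set, and outside this set $\partial_\lambda p(G_i)\to\partial_\lambda\Phi_d$. Fix such a point, and let $\nu$ be the measure that we attached to $\eta$ in the proof of Theorem~\ref{main}.

Let $W^{(s)}$ and $\Phi_d^{(s)}$ be obtained by replacing $\mu$ by $\mu+s$, or $\varepsilon$ by $e^s\varepsilon$, according to the choice of $\lambda$. The function $f_s=\ln(W^{(s)}/W)$ is convex in $s$, and $f_0=0$. Since $W^{(s)}\in L^2(m^d)$, we have $\int e^{f_s}d\nu<\infty$ for all $s$. The inequalities $-f_{-s}\leq sf_0'\leq f_s$ then show that $f_s$ and $f_0'$ are $\nu$-integrable. Apply Proposition~\ref{var} to the same $\nu$ and the kernel $W^{(s)}$. We get
$$\Phi_d^{(s)}\geq B(\eta)+\int f_s\,d\nu\geq\Phi_d+s\int f_0'\,d\nu.$$
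This holds for both signs of $s$, so the derivative of $\Phi_d^{(s)}$ at $0$ is $\int f_0'\,d\nu$. This gives \eqref{obs-eq}.

(b) For $\beta\geq1$, the entropy of the Gibbs state is at most $Cv(G)$, by subadditivity, \eqref{ent} and Lemma~\ref{density}. Hence
$$e_0(G)-\frac C\beta\leq-\frac{p(G)}\beta\leq e_0(G)$$
for every $G$. So we may let $\beta\to\infty$ in Theorems~\ref{main} and~\ref{extremal}.
\end{proof}

\section{Concluding remarks and open problems}\label{end}

\subsection{Concluding remarks}
The order parameter of \cite{STZ} is defined by adding a source and letting it tend to $0$. By convexity and Theorem~\ref{main}, its value in the thermodynamic limit is $1/(2\beta)$ times the right derivative of $\Phi_d$ at $\varepsilon=0$. So the cavity formula determines the superfluid region exactly.

The truncated model with $N=1$ is the gas of hard-core bosons, or equivalently the spin-$\frac12$ XY model in a field. Theorems~\ref{main} and~\ref{BS} hold for it with the same proofs: one keeps $N=1$ and only lets the added source tend to $0$. Theorem~\ref{lift} follows by letting $U\to\infty$, and so Theorem~\ref{extremal} holds too.

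\subsection{Open problems}
We have identified the cavity solutions that give the free energy, but we have not shown that they are unique. The strip in Lemma~\ref{LY} shrinks as $N$ grows, and for this reason we proved the convergence of the iteration only for the truncated models.

\begin{Prob}
Let $\varepsilon>0$. Does \eqref{cav} have exactly one solution, and does its iteration converge to it?
\end{Prob}

Our results concern the order parameter defined through a source. They do not give off-diagonal long-range order without a source.

\begin{Prob}
Let $\varepsilon=0$, and let $G$ be a random $d$--regular graph. Does the condensate density $v(G)^{-2}\sum_{u,v}\langle a_u^\dagger a_v\rangle$ converge to the square of the order parameter?
\end{Prob}

\begin{Prob}
Is it true that $Z(G')\leq Z(G)^k$ for every $k$-fold cover $G'$ of $G$?
\end{Prob}

\end{document}
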